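\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{thm}{Theorem}[section]
\newtheorem{la}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Number}[thm]{\!\!}
\newenvironment{numba}{\begin{Number}\rm}{\end{Number}}
\newenvironment{proof}{{\noindent\bf Proof.}}%
 {\nopagebreak\hspace*{\fill}$\Box$\medskip\par}
\newcommand{\Punkt}{\nopagebreak\hspace*{\fill}$\Box$\medskip\par}
\newcommand{\N}{{\mathbb N}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\sub}{\subseteq}
\newcommand{\ve}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cu}{{\mathfrak u}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Flux}{Flux}
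\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Div}{Div}

\begin{document}
\begin{center}
{\Large\bf Volume-preserving diffeomorphism groups\\[2mm] of class $C^r$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\begin{abstract}
\noindent
Let $M$ be a closed connected manifold of dimension $n\geq 3$ with a volume form, and let $r\geq 2$ be an integer. We prove that the volume-preserving $C^r$-diffeomorphisms of $M$ with vanishing flux form a simple group. For $r=\infty$ this is a theorem of Thurston. On the way, we show that the volume-preserving $C^r$-diffeomorphisms form a Banach submanifold of $\Diff^r(M)$, although elliptic estimates fail in this class.
\end{abstract}
{\bf Classification:} 57S05 (primary); 58D05, 22E65 (secondary)

\section*{Introduction and statement of the main results}
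The normal subgroups of the classical groups of smooth diffeomorphisms are well understood (see \cite{Ban}). In particular, Thurston proved that the smooth volume-preserving diffeomorphisms with vanishing flux form a simple group in dimensions $n\geq3$ (\cite{Thu}; see \cite[Chapter 5]{Ban}). Fathi obtained the analogue for homeomorphisms \cite{Fat}. In finite differentiability, Mather showed that the identity component of $\Diff^r(M)$ is simple for $r\neq n+1$ (\cite{Mat}; see \cite{CKK} for a recent account). His proof rescales supports, which volume-preserving maps cannot do. We know of no integer $r\geq 1$ for which the volume-preserving problem has been decided when $n\geq 3$. This article solves it for all $r\geq 2$.

Let $M$ be a closed connected $n$-manifold with a smooth volume form~$\mu$. Write $\Diff^r_\mu(M)$ for the group of $C^r$-diffeomorphisms preserving $\mu$, with the $C^r$-topology, and $\Diff^r_\mu(M)_0$ for the path component of the identity. Given a path $(f_t)$ in this group with $f_0=\id$ and a closed $1$-form $\alpha$, integrate $\alpha$ along $t\mapsto f_t(x)$ and then integrate over $x\in M$. This defines the \emph{flux} of the path, an element of $H^1(M,\R)^*\cong H^{n-1}(M,\R)$. The fluxes of loops form a subgroup $\Gamma$, and one obtains a surjective homomorphism
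\[
\Flux\colon \Diff^r_\mu(M)_0\to H^{n-1}(M,\R)/\Gamma .
\]
The main result is proved in Section~\ref{secsimple}:\\[3mm]
{\bf Theorem A.} \emph{Let $n\geq 3$ and $r\geq 2$ be integers. Then $\ker(\Flux)$ is simple, and it is the commutator subgroup of $\Diff^r_\mu(M)_0$. The group of volume-preserving $C^r$-diffeomorphisms of $\R^n$ which are isotopic to the identity through such maps, with supports in a compact set, is simple as well.}\\[3mm]
For a compact set $K\sub\R^n$, let $G_K$ be the group of $C^r$-diffeomorphisms $f$ of $\R^n$ with $\det Df=1$ which are the identity outside $K$. Let $\nu(f)$ be the $C^r$-norm of $f-\id$. Theorem~A rests on a local statement in which no derivatives are lost (see Sections \ref{secred} and \ref{seccomm}):\\[3mm]
{\bf Theorem B.} \emph{Let $n\geq 3$ and $r\geq 2$ be integers, and let $K,K'\sub\R^n$ be cubes with $K$ in the interior of $K'$. There are $m\in\N$ and $\delta_0>0$ such that every $f\in G_K$ with $\nu(f)\leq\delta_0$ is a product of $m$ commutators of elements $h\in G_{K'}$ with $\nu(h)\leq m\,\nu(f)^{1/2}$.}\\[3mm]
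Local forms of perfectness for smooth diffeomorphisms, without a volume constraint, can be found in \cite{HRT} and \cite{EaM}.

The first obstacle is the absence of a chart. In Sobolev and H\"older classes, the condition $\det Df=1$ is handled by elliptic theory (see \cite{EbM}, \cite{DaM}). The necessary estimates fail for supremum norms, and there are continuous densities which are not Jacobians of $C^1$-maps (\cite{BuK}, \cite{McM}). Even the approximation of volume-preserving maps by smooth ones is delicate (\cite{Zeh}, \cite{Avi}).

Gl\"ockner and Neeb \cite{GaN} study the diffeomorphisms of a compact convex set $K$ in the affine coordinate $f\mapsto f-\id$. Convexity takes the place of boundary regularity, and nonlinear equations are solved as fixed point problems with parameters. We show that the volume constraint can be straightened in this coordinate without leaving $K$. Let $E_K$ be the Banach space of $C^r$-vector fields on $\R^n$ which vanish outside~$K$, and $V_K$ its subspace of divergence-free fields. In Section~\ref{secchart} we prove:\\[3mm]
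{\bf Theorem C.} \emph{Let $n,r\geq 2$ be integers and $K\sub\R^n$ a compact convex set with non-empty interior. There is a continuous polynomial map $\Psi\colon E_K\to E_K$ with $\Psi(0)=0$, $\Psi'(0)=\id$ and
\[
\det(I+Du)-1=\dv\Psi(u)\quad\mbox{for all $u\in E_K$.}
\]
Hence $G_K$ is a smooth submanifold of $\id+E_K$, modelled on $V_K$. Likewise, $\Diff^r_\mu(M)$ is a smooth submanifold of $\Diff^r(M)$, modelled on the divergence-free $C^r$-vector fields. In particular, it is locally contractible.}\\[3mm]
The construction combines Bogovski\u{\i}'s kernel (see \cite{CaM}) with the idea behind Bony's paraproduct \cite{Bon}.

The second obstacle is the absence of contractions. Like Mather, we reduce the norm of $f$ modulo commutators, but the mechanism is different. Theorem~C lets us cut $f$ into many small factors. Translating these suitably makes $D^rf$ small in the mean. A truncation, modelled on the solenoidal Lipschitz truncation of \cite{BDS}, confines what is left to cubes of small total volume (Section~\ref{sectrunc}). The restrictions to these cubes are cut up again and moved apart by matrices in $\SL_n(\R)$ (Section~\ref{secspread}). For this we use the restricted spectral gap theorem of Boutonnet, Ioana and Salehi Golsefidy \cite{BIS}, which extends work of Bourgain and Yehudayoff \cite{BaY}. Our way of choosing the matrices adapts the reservation technique for routing in expander graphs (cf.\ \cite{FFP}, \cite{ALM}). The concluding infinite product follows Fathi \cite{Fat}.

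The case $r=1$ is not settled here: Lemma~\ref{multi} needs two derivatives. The hypothesis $n\geq 3$ is used in Lemma~\ref{smoothpart}. Theorem~B is false for $n=2$, because of the Calabi invariant.

\section{Preliminaries and notation}
Throughout, $n,r\geq 2$ are integers. Cubes have edges parallel to the axes, and they are closed unless stated otherwise. We write $|S|$ for Lebesgue measure and $\#T$ for cardinality. Our conventions are $[f,g]=fgf^{-1}g^{-1}$ for diffeomorphisms and $[Z,Y]=DY\cdot Z-DZ\cdot Y$ for vector fields. The flow of $Z$ is $\Fl^Z_t$. The letter $C$ stands for positive constants which depend only on $n$ and~$r$, and, in Sections \ref{secaux} and \ref{secchart}, on the convex sets fixed there. The maximal function $\cM h(x)$ is the supremum of the averages of $|h|$ over the cubes containing~$x$. The operator $\cM$ is of weak type $(1,1)$ and bounded on $L^2$ (see \cite{Ste}).

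\begin{numba}\label{norms}
Using Euclidean norms on tensors, put
\[
|u|_j:=\sup_x|D^ju(x)|,\qquad \|u\|:=\max_{0\leq j\leq r}|u|_j,\qquad \|u\|':=\max_{1\leq j\leq r}|u|_j .
\]
Thus $\nu(f)=\|f-\id\|$. If $Q$ is a cube of side at most $1$, Taylor's formula gives $\|u\|\leq C|u|_r$ for $u\in E_Q$. If $u\in E_K$ and $|u|_1<1$, then $\id+u$ is a $C^r$-diffeomorphism of $\R^n$ which preserves $K$ (cf.\ \cite[Section 3]{GaN}). Elements of $G_{Q_1},\ldots,G_{Q_m}$ commute if the $Q_j$ have disjoint interiors, and then $\nu(h_1\cdots h_m)=\max_j\nu(h_j)$.
\end{numba}

\begin{numba}\label{chain}
If $\nu(g)\leq\frac12$, the Chain Rule gives $\|u\circ g^{\pm1}\|\leq C\|u\|$. Hence
\[
\nu(fg^{-1})\leq C\|f-g\|,\qquad \nu(g^{-1})\leq C\nu(g).
\]
Since $fg-\id=(f-\id)\circ g+(g-\id)$, induction shows that
\[
\nu(g_1\cdots g_m)\leq C\sum_j\nu(g_j)
\]
whenever the sum is below a threshold. Neither $C$ nor the threshold depends on $m$. Finally, let $g$ be a smooth diffeomorphism and $h=\id+u$ with $\|u\|\leq\frac12$. Then
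\[
ghg^{-1}-\id=\Big(\int_0^1Dg(\id+tu)\,u\,dt\Big)\circ g^{-1}.
\]
So $\nu(ghg^{-1})\leq C_g\nu(h)$, where $C_g$ only depends on bounds for the derivatives of $g^{\pm1}$ of orders $1,\ldots,r+1$.
\end{numba}

\begin{numba}\label{potential}
For an antisymmetric matrix function $A$, the vector field $\Div A$ with components $\sum_j\partial_jA_{ij}$ is divergence-free. We use the following converse, which is the case of $(n-1)$-forms in \cite[Sections 3 and 4.1]{CaM}. \emph{For each cube $K$, there is a linear map $X\mapsto A$ from $V_K$ to antisymmetric matrix functions vanishing outside~$K$, such that $X=\Div A$ and}
\[
\|A\|_{W^{k+1,p}}\leq C_{K,k,p}\|X\|_{W^{k,p}}\quad\mbox{\emph{for all $k\geq0$ and $1<p<\infty$.}}
\]
From now on, $p:=2n$. By Morrey's inequality, the $C^k$-norm of $A$ is bounded by a multiple of the $C^k$-norm of $X$.
\end{numba}

\begin{numba}\label{gap}
The next fact is \cite[Corollary C]{BIS} for the dense subgroup $\SL_n({\mathbb Q})$ of $\SL_n(\R)$ and the homogeneous space $\R^n\setminus\{0\}$. \emph{Let $L\sub\R^n\setminus\{0\}$ be compact and $U$ a symmetric identity neighbourhood in $\SL_n(\R)$. There are a finite non-empty family $T_0$ of elements of $U$ and a finite-dimensional subspace $F_0\sub L^2(L)$ such that the operator
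\[
Ph:=\frac1{\#T_0}\sum_{\gamma\in T_0}h\circ\gamma^{-1}
\]
satisfies $\|Ph\|_{L^2}\leq\frac12\|h\|_{L^2}$ for all $h\in L^2(L)$ orthogonal to $F_0$.} Here and below, families of matrices may have repeated members, which count as distinct.
\end{numba}

\section{Auxiliary results}\label{secaux}
Fix a compact convex set $K\sub\R^n$ with non-empty interior, and a smooth function $\rho$ with support in $K$ and integral $1$. For $u$ of class $C^r$ on $\R^n$ and $s\geq 0$, define
\[
A_su(x):=\int\rho(y)\,u(x+s(x-y))\,dy,\qquad S_s:=2A_s-A_{2s}.
\]
The point $x$ lies on the segment from $y$ to $x+s(x-y)$. By convexity, $S_su$ therefore vanishes outside $K$ if $u$ does.

\begin{la}\label{smoothing}
The function $S_su(x)$ is smooth in $(s,x)$ for $s>0$, and $D^jS_su\to D^ju$ uniformly on $K$ as $s\to0$, for $j\leq r$. On $K$ we have, for $0<s\leq1$:
\begin{itemize}
\item[\rm(a)] $|D^jS_su|\leq C\|u\|'$ for $1\leq j\leq r$, and $|D^{r+1}S_su|\leq Cs^{-1}\|u\|'$;
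\item[\rm(b)] $|D^j\partial_sS_su|\leq C\|u\|'$ for $0\leq j\leq r-1$;
\item[\rm(c)] $|\partial_sS_su|\leq Cs\|u\|'$.
\end{itemize}
\end{la}
\begin{proof}
We have $D^jA_su=(1+s)^jA_sD^ju$ for $j\leq r$, and
\[
A_su(x)=s^{-n}\int\rho\Big(\frac{(1+s)x-z}{s}\Big)u(z)\,dz .
\]
These formulas give the smoothness, the convergence and (a); for the last estimate in (a), one derivative is put on $\rho$. Next,
\[
\partial_sS_su(x)=2\int\rho(y)\big(Du(x+s(x-y))-Du(x+2s(x-y))\big)(x-y)\,dy.
\]
Differentiating in $x$ gives (b). The Mean Value Theorem gives (c), as $r\geq2$.
\end{proof}

\begin{la}\label{multi}
Let $1\leq k<n$, and let $u_0,\ldots,u_k$ be real-valued $C^r$-functions, at least one of which vanishes outside $K$. Put $q_s:=\prod_{i=1}^k\partial_{a_i}S_su_i$ with arbitrary indices $a_i$. Then
\[
I_\ve:=\int_\ve^1q_s\,\partial_sS_su_0\,ds
\]
converges in the $C^r$-norm as $\ve\to0$. The limit vanishes outside $K$ and has norm at most $C\prod_{i=0}^k\|u_i\|'$.
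\end{la}
\begin{proof}
The integrand vanishes outside $K$. We may assume that $\|u_i\|'\leq1$ for all $i$. For $|\alpha|\leq r$, the derivative $\partial^\alpha$ of the integrand is a sum of terms
\[
\partial^\beta q_s\cdot\partial^{\alpha-\beta}\partial_sS_su_0 .
\]
If $|\beta|<r$ and $|\alpha-\beta|<r$, both factors are bounded, by Lemma~\ref{smoothing}\,(a) and~(b). If $|\beta|=r$, the first factor is at most $C/s$ and the second at most $Cs$. There remains the case $\beta=0$, $|\alpha|=r$, where we integrate by parts:
\[
\int_\ve^1q_s\,\partial_s\partial^\alpha S_su_0\,ds=\big[q_s\,\partial^\alpha S_su_0\big]_{s=\ve}^{s=1}-\int_\ve^1\partial_sq_s\cdot\partial^\alpha S_su_0\,ds .
\]
The boundary term is bounded and converges uniformly. The new integrand is bounded, by (a) and by (b) with $j=1\leq r-1$. So all derivatives of $I_\ve$ up to order $r$ are bounded by $C$ and converge uniformly.
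\end{proof}

\section{Submanifold structure and Theorem C}\label{secchart}
We need the map $\Psi$ of Theorem C with a parameter $v$, which will describe a background diffeomorphism $\id+v$. Let $E'$ be the Banach space of $C^r$-maps $v\colon\R^n\to\R^n$ with $\|v\|'<\infty$, modulo constants. Let $K$ be as in Section~\ref{secaux}.

\begin{prop}\label{psi}
There is a continuous polynomial map $\Psi_K\colon E'\times E_K\to E_K$ such that
\begin{equation}\label{divpsi}
\dv\Psi_K(v,w)=\det(I+Dv+Dw)-\det(I+Dv).
\end{equation}
Moreover, $\Psi_K(v,w)-w$ is a sum of terms of total degree at least $2$, each of degree at least $1$ in $w$.
\end{prop}
\begin{proof}
Write $v_s:=S_sv$, $w_s:=S_sw$ and $J(u):=\adj(I+Du)$, and denote $\partial_s$ by a dot. Define
\[
\Psi_K(v,w):=\int_0^1J(v_1+tw_1)w_1\,dt-\int_0^1\big(J(v_s+w_s)(\dot v_s+\dot w_s)-J(v_s)\dot v_s\big)\,ds,
\]
where the second integral is the limit of $\int_\ve^1$. Expand both integrands into monomials. Those not containing $w$ cancel. The linear ones contribute $w_1-(w_1-w)=w$. The remaining ones define bounded multilinear maps with values in $E_K$, by Lemma~\ref{smoothing}\,(a) for the first integral and by Lemma~\ref{multi} for the second.

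For a smooth family $u_s$, Piola's identity gives
\[
\partial_s\det(I+Du_s)=\dv\big(J(u_s)\dot u_s\big).
\]
Let $\Delta(v,w)$ be the right hand side of (\ref{divpsi}). Then the first integral has divergence $\Delta(v_1,w_1)$. The second, taken over $[\ve,1]$, has divergence $\Delta(v_1,w_1)-\Delta(v_\ve,w_\ve)$. Letting $\ve\to0$ proves (\ref{divpsi}).
\end{proof}

\begin{numba}\label{defW}
By the Implicit Function Theorem, the equation $\Psi_K(v,w)=X$ has a unique small solution $w=W_K(v,X)$ for all small $(v,X)\in E'\times E_K$. The map $W_K$ is smooth, and
\begin{equation}\label{estW}
\|W_K(v,X)-X\|\leq C(\|v\|'+\|X\|)\|X\|.
\end{equation}
If $X\in V_K$, then adding $W_K(v,X)$ to $\id+v$ does not change the Jacobian determinant.
\end{numba}

\begin{numba}\label{mfd}
On the closed manifold $M$, choose a Riemannian metric with volume form $\mu$. A chart of $\Diff^r(M)$ is given by $u\mapsto\phi_u$, where $u$ is a small $C^r$-vector field and $\phi_u(x):=\exp_xu(x)$. Right translations of $\Diff^r(M)$ are smooth, and so are superposition operators defined by smooth maps (see \cite{Pal}).

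A \emph{box} is an open subset of $M$ identified with an open cube by a smooth chart which takes $\mu$ to the standard volume form. Every point lies in a box. Fix boxes $U_1,\ldots,U_m$ and cubes $Q_j\sub U_j$ whose interiors cover $M$. Let $(\psi_j)$ be a smooth partition of unity subordinate to these interiors. Let $\zeta_j$ be a smooth function with compact support in $U_j$ which is $1$ near $Q_j$. For $\phi$ near the identity, put $v^j(\phi):=\zeta_j\cdot(\phi-\id)\in E'$, computed in the chart of $U_j$.
\end{numba}

\noindent{\bf Proof of Theorem C.} Take $\Psi:=\Psi_K(0,\cdot)$. It is a local diffeomorphism at $0$, and for small $u$ we have $\id+u\in G_K$ if and only if $\Psi(u)\in V_K$. This is a submanifold chart at the identity. Right translations by elements of $G_K$ are affine homeomorphisms of $\id+E_K$, and they provide charts at the other points.

On $M$, let $\phi_j:=\phi_{(\psi_1+\cdots+\psi_j)u}$ and $\phi_0:=\id$. Then $\phi_j$ and $\phi_{j-1}$ agree outside $Q_j$, and in the chart of $U_j$ they differ by some $w_j\in E_{Q_j}$. Define a $C^r$-vector field on $M$ by
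\[
\Psi_M(u):=\sum_{j=1}^m\Psi_{Q_j}\big(v^j(\phi_{j-1}),w_j\big).
\]
The map $\Psi_M$ is smooth near $0$, with $\Psi_M(0)=0$ and $\Psi_M'(0)u=\sum_j\psi_ju=u$. Summing (\ref{divpsi}) over $j$ gives $\phi_u^*\mu-\mu=(\dv\Psi_M(u))\,\mu$. We conclude as before.\Punkt

The following consequences are uniform in the size of the cube.

\begin{la}\label{slice}
There are $C,\delta_1>0$, depending only on $n$ and $r$, with the following properties for all cubes $Q$ of side $\ell\leq1$ and all $\delta\leq\delta_1$.
\begin{itemize}
\item[\rm(a)] If $\|v\|'\leq\delta$, $X\in V_Q$ and $\|X\|\leq\delta$, there is $w\in E_Q$ with $\|w-X\|\leq C\delta^2$ and $\det(I+Dv+Dw)=\det(I+Dv)$.
\item[\rm(b)] If $f\in G_Q$ and $\nu(f)\leq\delta$, there are $X\in V_Q$ and a path $(f_t)_{t\in[0,1]}$ in $G_Q$ from $\id$ to $f$ with $\|f_t-f_s-(t-s)X\|\leq C|t-s|\delta^2$. In particular, $\|f-\id-X\|\leq C\delta^2$.
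\item[\rm(c)] For $f$ as in {\rm(b)} and each $q\in\N$, we have $f=h_q\cdots h_1$ with $h_j\in G_Q$,
\[
\nu(h_j)\leq C\delta/q\quad\mbox{and}\quad|h_j-\id|_0\leq C(|f-\id|_0+\delta^2)/q .
\]
\end{itemize}
\end{la}
\begin{proof}
For the unit cube, (a) is \ref{defW}. For (b), take $X:=\Psi_Q(0,f-\id)$ and $f_t:=\id+W_Q(0,tX)$, and note that $\|\partial_tf_t-X\|\leq C\|X\|^2$.

For $Q=x_0+[0,\ell]^n$, replace each field $u$ by $\wt u(x):=u(x_0+\ell x)/\ell$. This does not increase $\|\cdot\|'$. On $E_Q$, it multiplies $\|\cdot\|$ by $\ell^{r-1}$, up to factors between $1/C$ and $C$. The rescaled errors are thus bounded by $C\delta\cdot\ell^{r-1}\delta$ (times $|t-s|$ in (b)), and scaling back gives (a) and (b).

For (c), put $h_j:=f_{j/q}f_{(j-1)/q}^{-1}$ and use \ref{chain}.
\end{proof}

\begin{la}\label{frag}
\begin{itemize}
\item[\rm(a)] Let $K$ be a cube and $Q_1,\ldots,Q_m\sub K$ cubes whose interiors relative to $K$ cover $K$. Every $f\in G_K$ near the identity is a product $h_1\cdots h_m$ with $h_j\in G_{Q_j}$ and $\nu(h_j)\leq C\nu(f)$.
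\item[\rm(b)] In the situation of {\rm\ref{mfd}}, let $\cH$ be the space of vector fields $Z$ for which $i_Z\mu$ is harmonic. Every $f\in\Diff^r_\mu(M)$ near the identity is a product $\Fl_1^Zh_1\cdots h_m$ with $Z\in\cH$ and $h_j\in G_{Q_j}$. Here $Z\to0$ and $h_j\to\id$ as $f\to\id$.
\end{itemize}
\end{la}
\begin{proof}
(a) Choose smooth functions $\psi_j$ with sum $1$ on $K$ such that the support of $\psi_j$ meets $K$ only within $Q_j$. For $X\in V_K$ with potential $A$ as in \ref{potential}, put
\[
X_j:=\Div(\psi_jA)=\psi_jX+A\nabla\psi_j .
\]
Then $X\mapsto X_j$ is a bounded linear map $V_K\to V_{Q_j}$, and $\sum_jX_j=X$. For small $X$, define
\[
\phi_0:=\id,\qquad\phi_j:=\phi_{j-1}+W_{Q_j}(\phi_{j-1}-\id,X_j).
\]
All $\phi_j$ lie in $G_K$. The map $X\mapsto\Psi(\phi_m-\id)\in V_K$ is smooth. It fixes $0$ and has derivative $\id$ there, by (\ref{estW}). By the Inverse Function Theorem, every $f$ near the identity equals $\phi_m$ for some $X$ with $\|X\|\leq C\nu(f)$. Put $h_j:=\phi_{j-1}^{-1}\phi_j$.

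(b) For a divergence-free $C^r$-field $X$, Hodge theory gives $i_X\mu=i_Z\mu+dA$, where $Z\in\cH$ and $A$ depend linearly on $X$. The $W^{r+1,p}$-norm of $A$, and hence its $C^r$-norm, is bounded by a multiple of the $C^r$-norm of $X$. Define $X_j\in V_{Q_j}$ by $i_{X_j}\mu=d\psi_j\wedge A+\psi_j\,dA$. Let $\phi_0:=\Fl_1^Z$, and obtain $\phi_j$ from $\phi_{j-1}$ by adding $W_{Q_j}(v^j(\phi_{j-1}),X_j)$ in the chart of $U_j$. Now argue as in (a), with $\Psi_M$ in place of $\Psi$.
\end{proof}

\section{Truncation of divergence-free vector fields}\label{sectrunc}
We fix some sets for Sections \ref{sectrunc} to \ref{seccomm}. Let $B$ and $B'$ be the closed balls with centre $\frac45e_1$ and radii $\frac25$ and $\frac7{20}$. Then $B\sub\{\frac25\leq|x|\leq\frac65\}$, so the balls $4^{-k}B$ are pairwise disjoint. Put
\[
K_j:=e_1+[-ja,ja]^n,
\]
where $a=a(n)>0$ is so small that $K_{13}$ and $\frac12K_1$ lie in the interior of $B'$.

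\begin{la}\label{trunc}
Let $X\in V_{K_5}$ be smooth and $t>0$. There are a finite set $\cQ$ of cubes, each meeting $K_5$, and fields $X_Q\in V_Q$ for $Q\in\cQ$, such that:
\begin{itemize}
\item[\rm(a)] $\sum_Q|Q|\leq Ct^{-p}\int|D^rX|^p$, and each cube of $\cQ$ meets at most $C$ others;
\item[\rm(b)] $|X_Q|_r\leq|X|_r+Ct$ and $|X-\sum_QX_Q|_r\leq Ct$.
\end{itemize}
\end{la}
\begin{proof}
Let $A$ be the potential from \ref{potential} and $h:=|D^rX|+|D^{r+1}A|$. By \ref{potential} and Poincar\'e's inequality, $\int h^p\leq C\int|D^rX|^p$. The open set $\Omega:=\{\cM(h^p)>t^p\}$ contains $\{h>t\}$, and $|\Omega|\leq Ct^{-p}\int h^p$.

Whitney's construction \cite[Chapter VI, \S1]{Ste} gives a locally finite cover of $\Omega$ by cubes $Q\sub\Omega$, of sides $\ell_Q$, with the following properties. Each cube meets at most $C$ others, and its $C$-fold dilate is not contained in $\Omega$. There is a smooth partition of unity $(\psi_Q)$ on $\Omega$ such that $\psi_Q$ has support in $Q$ and $|\psi_Q|_j\leq C\ell_Q^{-j}$ for $j\leq r+1$.

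The average of $h^p$ over $Q$ is thus at most $Ct^p$. Let $P_Q$ be the Taylor polynomial of $A$ of order $r$ at the centre of $Q$. Since $p>n$, Morrey's inequality gives
\[
|D^j(A-P_Q)|\leq Ct\,\ell_Q^{\,r+1-j}\quad\mbox{on $Q$, for $0\leq j\leq r$.}
\]
Put $X_Q:=\Div(\psi_Q(A-P_Q))$. As $D^r\Div P_Q=0$, the Leibniz rule yields
\begin{equation}\label{top}
|D^rX_Q-\psi_QD^rX|\leq Ct .
\end{equation}
Let $\cQ$ consist of the finitely many cubes which meet the compact subset $\{|D^rX|\geq2t\}$ of $\Omega$. Then (a) holds. Moreover, $|(1-\sum_{Q\in\cQ}\psi_Q)D^rX|\leq2t$ everywhere. Together with (\ref{top}) and the bounded overlap, this proves (b).
\end{proof}

\section{Spreading out sets of small measure}\label{secspread}
Fix a ball $\cu$ around $0$ in $\mathfrak{sl}_n(\R)$ so small that every $\gamma\in\exp\cu$ maps $K_{12}$ into $K_{13}$, and $\gamma^{\pm1}$ has operator norm at most $2$.

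\begin{la}\label{expand}
For each $\lambda>0$, there are a finite non-empty family $T$ in $\exp\cu$ and $\beta>0$ such that
\[
\Big\|\frac1{\#T}\sum_{\gamma\in T}{\bf 1}_{\gamma S}\Big\|_{L^2}\leq\lambda|S|^{1/2}
\]
for all measurable $S\sub K_{12}$ with $|S|\leq2\beta$.
\end{la}
\begin{proof}
Choose $k$ with $2^{-k}\leq\lambda/2$ and a symmetric identity neighbourhood $U$ with $U^k\sub\exp\cu$. Apply \ref{gap} with $L=K_{13}$. The operator $h\mapsto P({\bf 1}_Lh)$ is the sum of an operator of finite rank and one of norm at most $\frac12$. Its $k$th power is therefore the sum of an operator $P_0$ of finite rank and one of norm at most $\lambda/2$. On $L^2(K_{12})$, this power equals $P^k$, which is the average over the family $T$ of all $k$-fold products from $T_0$.

For each $\phi\in L^2$, we have $|\langle{\bf 1}_S,\phi\rangle|\leq|S|^{1/2}\|{\bf 1}_S\phi\|_{L^2}$, and the last factor tends to $0$ with $|S|$. Hence $\|P_0{\bf 1}_S\|_{L^2}\leq\frac\lambda2|S|^{1/2}$ when $|S|$ is small enough.
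\end{proof}

The \emph{base cubes} are the $2^n$ cubes $e_1+I_1\times\cdots\times I_n\sub K_{12}$, where each $I_i$ is $[-12a,6a]$ or $[-6a,12a]$. The \emph{dyadic cubes of generation $k$} of a base cube arise by bisecting its edges $k$ times. We use the well-known one-third trick; Appendix~\ref{appA} contains the proof.

\begin{la}\label{third}
Each cube $Q\sub K_6$ of side $\ell<6a$ lies in the interior of a dyadic cube of side at most $6\ell$ of some base cube.
\end{la}

In the next statement, the cubes may have arbitrarily many different sizes.

\begin{prop}\label{route}
For each $\theta\in\,]0,1[$, there are a finite family $T$ in $\exp\cu$ and $\beta>0$ with the following property. Let $\cU$ be a finite set of dyadic cubes of one base cube, with $|\bigcup\cU|\leq\beta$. Then there are a finite set $\cR$ of dyadic cubes of this base cube, with disjoint interiors, and subfamilies $T_R\sub T$ for $R\in\cR$, such that:
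\begin{itemize}
\item[\rm(a)] every cube of $\cU$ is contained in a cube of $\cR$;
\item[\rm(b)] $\#T_R\geq\frac12\#T$ for all $R\in\cR$;
\item[\rm(c)] the pairs $(R,\gamma)$ with $\gamma\in T_R$ can be coloured with at most $3\theta\,\#T$ colours so that distinct pairs of the same colour have disjoint images $\gamma R$.
\end{itemize}
\end{prop}
\begin{proof}
Take $T$ and $\beta$ from Lemma~\ref{expand}, for a number $\lambda$ to be specified. Repeating all members of $T$ equally often, we may assume that $\theta\,\#T\geq1$.

Let $\cF$ be a finite set of dyadic cubes with disjoint interiors, and $R$ a dyadic cube. Call $\gamma\in T$ \emph{crowded} for $(R,\cF)$ if $\gamma R$ meets $\gamma'R'$ for more than $\theta\,\#T$ pairs $(R',\gamma')\in\cF\times T$ with $|R'|\geq|R|$. Call $R$ \emph{blocked} by $\cF$ if more than $\frac14\#T$ members of $T$ are crowded. A blocked cube remains blocked when $\cF$ grows.\smallskip

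\emph{Claim. If $S:=\bigcup\cF$ has measure at most $2\beta$, then the union of the cubes blocked by $\cF$ has measure at most $\frac12|S|$.}\smallskip

Put $h:=(\#T)^{-1}\sum_{\gamma}{\bf 1}_{\gamma S}$. Suppose that $\gamma$ is crowded for $(R,\cF)$, where $R$ has side $\ell$. For each pair $(R',\gamma')$ which is counted, $R'$ contains a cube of side $\ell$ whose image under $\gamma'$ meets $\gamma R$. These images have volume $\ell^n$, and they lie in one cube of side $C\ell$ containing $\gamma R$. For fixed $\gamma'$, their interiors are disjoint. So the integral of $h$ over that cube is at least $\theta\ell^n$, and
\[
\gamma R\sub H:=\{\cM h\geq\theta/C\}.
\]
By the maximal theorem and Lemma~\ref{expand}, $|H|\leq C\theta^{-2}\lambda^2|S|$. On every blocked cube, $(\#T)^{-1}\sum_\gamma{\bf 1}_{\gamma^{-1}H}>\frac14$. The union of these cubes therefore has measure at most $4|H|$. The claim follows if we choose $\lambda$ as a sufficiently small multiple of $\theta$.\smallskip

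\emph{Construction of $\cR$.} Start with $\cF_{-1}:=\emptyset$, and let $k$ run from $0$ to the last generation $k_0$ occurring in $\cU$. Call a cube of generation $k$ \emph{available} if it is not contained in a cube of $\cF_{k-1}$. Add to $\cF_{k-1}$, one at a time, the available cubes of generation $k$ which belong to $\cU$. Then, as long as an available cube of generation $k$ has not been added and is blocked by the current set, add it. Call the result $\cF_k$.

At all times, the union of the current set has measure at most $2\beta$. Indeed, after an addition every cube belongs to $\cU$ or is blocked by the preceding set. By induction and the claim, the measure is at most $\beta+\beta$. Put $\cR:=\cF_{k_0}$. Then (a) holds.\smallskip

\emph{Choice of $T_R$.} Let $R\in\cW_k:=\cF_k\setminus\cF_{k-1}$. Then $R$ is not blocked by $\cF_{k-1}$. This is clear for $k=0$. For $k\geq1$, the parent of $R$ was available at stage $k-1$ and was not added, so it is not blocked by $\cF_{k-1}$. All cubes of $\cF_{k-1}$ are at least as large as the parent. Hence every $\gamma$ which is crowded for $(R,\cF_{k-1})$ is also crowded for the parent, and the assertion follows.

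By the claim, every non-empty subset $\cW\sub\cW_k$ has a member which is not blocked by $\cW$. Removing such members successively and reversing the order, we enumerate $\cW_k$ so that no $R$ is blocked by the set $\cW(R)$ consisting of $R$ and its predecessors in $\cW_k$. Let $T_R$ consist of those $\gamma$ which are crowded neither for $(R,\cF_{k-1})$ nor for $(R,\cW(R))$. Then (b) holds.

Order $\cR$ by generation, and within a generation by the enumeration. For $\gamma\in T_R$, the set $\gamma R$ meets $\gamma'R'$ for at most $2\theta\,\#T$ pairs in which $R'$ equals or precedes $R$. Greedy colouring thus needs at most $2\theta\,\#T+1\leq3\theta\,\#T$ colours.
\end{proof}

\section{Reduction of the norm}\label{secred}
From now on, $n\geq3$. The goal of this section is:

\begin{prop}\label{reduce}
For each $\kappa>0$, there are $m\in\N$ and $\delta_0>0$ with the following property. If $0<\delta\leq\delta_0$, $f\in G_{K_1}$ and $\nu(f)\leq\delta$, then $f=f'c$, where
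\[
f'\in G_{\frac12K_1},\qquad\nu(f')\leq\kappa\delta,
\]
and $c$ is a product of $m$ commutators of elements $h\in G_B$ with $\nu(h)\leq m\sqrt\delta$.
\end{prop}

\begin{numba}\label{sim}
Constants $C$ still depend only on $n$ and $r$. Constants implicit in $O(\cdot)$ may also depend on $\kappa$ and on parameters chosen in terms of $\kappa$, but not on $f$ or $\delta$. We always assume that $\delta$ is below a threshold depending on the same data.

For $f,f'\in G_B$ with $\nu(f),\nu(f')=O(\delta)$, write $f\sim f'$ if $f=f'c$, where $c$ is a product of $O(1)$ commutators of elements $h\in G_B$ with $\nu(h)=O(\sqrt\delta)$. By \ref{chain}, conjugating such a product by an element with $\nu=O(\delta)$ gives another one. Hence $\sim$ is symmetric, it may be chained $O(1)$ times, and it is compatible with products of $O(1)$ factors. Moreover, the factors of such a product may be permuted.

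An affine divergence-free field $Z$ has the form $\Div A$, with a polynomial $A$ depending linearly on $Z$. Fix a smooth function $\zeta$ with support in $B$ which is $1$ near $B'$. Then $\wt Z:=\Div(\zeta A)\in V_B$ is smooth and equals $Z$ near $B'$.
\end{numba}

\begin{la}\label{move}
Let $Z$ be an affine divergence-free field with coefficients $O(1)$, and $g:=\Fl^Z_1$. Let $L$ be a compact set with $\Fl^Z_t(L)\sub B'$ for $0\leq t\leq1$. If $h\in G_L$ and $\nu(h)=O(\delta)$, then $ghg^{-1}\sim h$.
\end{la}
\begin{proof}
Put $k:=\lceil\delta^{-1/2}\rceil$, $b:=\Fl^{\wt Z}_{1/k}$ and $h_j:=b^jhb^{-j}$. Then $\nu(b)=O(\sqrt\delta)$ and $h_k=ghg^{-1}$. By \ref{chain}, $\nu(h_j)=O(\delta)$ uniformly for $0\leq j\leq k$. So $d:=h_0h_1\cdots h_{k-1}$ satisfies $\nu(d)=O(\sqrt\delta)$. From $h\,bdb^{-1}=d\,h_k$ we get
\[
h_k=h\,[h^{-1},d^{-1}]\,[d^{-1},b].
\]
\end{proof}

The next lemma is a quantitative use of the perfectness of the Lie algebra of compactly supported divergence-free fields (cf.\ \cite{Lic}).

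\begin{la}\label{smoothpart}
Let $Y\in V_{K_2}$ be smooth, with $|Y|_k=O(\delta)$ for each fixed $k$. There is $c\in G_{K_3}$ with $c\sim\id$ and $\|c-\id-Y\|=O(\delta^{3/2})$.
\end{la}
\begin{proof}
For a function $\phi$, put $H_{ij}(\phi):=(\partial_j\phi)e_i-(\partial_i\phi)e_j$. By \ref{potential}, $Y=\sum_{i<j}H_{ij}(A_{ij})$. Since $n\geq3$, we can choose $k\notin\{i,j\}$. For $Z:=x_ke_k-x_ie_i$, direct computation gives
\[
[Z,H_{ij}(\phi)]=H_{ij}(Z\phi+\phi),\qquad Z\phi=\partial_k(x_k\phi)-\partial_i(x_i\phi).
\]
Hence
\[
H_{ij}(\phi)=[Z,H_{ij}(\phi)]-[e_k,H_{ij}(x_k\phi)]+[e_i,H_{ij}(x_i\phi)].
\]
Thus $Y=\delta\sum_l[\wt Z_l,Y_l]$ with at most $C$ terms. The $Z_l$ come from a fixed finite list of affine divergence-free fields, and the $Y_l\in V_{K_2}$ are smooth with $|Y_l|_k=O(1)$ for each fixed $k$.

Consider the commutator of $\Fl_s^{\wt Z_l}$ and $\Fl_t^{Y_l}$. It is the identity if $st=0$. For the appropriate order of the two flows, its mixed derivative at $s=t=0$ is $[\wt Z_l,Y_l]$. By Taylor's formula, its value $c_l$ at $s=t=\sqrt\delta$ satisfies
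\[
c_l=\id+\delta[\wt Z_l,Y_l]+O(\delta^{3/2})\quad\mbox{in the $C^{r+1}$-norm.}
\]
Also $c_l\in G_{K_3}$ for small $\delta$. The bound in $C^{r+1}$ ensures that $c:=\prod_lc_l$ differs from $\id+\sum_l(c_l-\id)$ by $O(\delta^2)$ in $C^r$.
\end{proof}

\noindent{\bf Proof of Proposition~\ref{reduce}.} The parameters are chosen in the following order. First comes $\theta\in\,]0,1[$, specified in Step~5. It determines $T$ and $\beta$ by Proposition~\ref{route}. Next come $\eta\in\,]0,a[$ and $q\in\N$, specified in Step~3. The threshold $\delta_0$ comes last.\medskip

\emph{Step 1: removing the smooth part.} By Lemma~\ref{slice}\,(b), there is $X\in V_{K_1}$ with $\|f-\id-X\|\leq C\delta^2$. Let $Y\in V_{K_2}$ be a mollification of $X$ at scale $\eta$. Then $\|Y\|\leq C\delta$, $|X-Y|_0\leq C\eta\delta$, and $|Y|_k=O(\delta)$ for each $k$. Take $c$ from Lemma~\ref{smoothpart} and put $f_1:=fc^{-1}$. Since $f_1-\id=(f-c)\circ c^{-1}$, we obtain
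\[
f\sim f_1\in G_{K_3},\qquad\nu(f_1)\leq C\delta,\qquad|f_1-\id|_0\leq C\eta\delta .
\]

\emph{Step 2: making the top derivative small in the mean.} By Lemma~\ref{slice}\,(c), $f_1=h_q\cdots h_1$, where $u_j:=h_j-\id\in E_{K_3}$ satisfies $\|u_j\|\leq C\delta/q$ and $|u_j|_0\leq C\eta\delta/q$. Let $\tau_y$ be the translation by $y$. For points $y_j\in[-a,a]^n$ to be chosen, put $\phi_0:=\id$ and
\[
\phi_j:=\tau_{y_j}h_j\tau_{y_j}^{-1}\circ\phi_{j-1}=\phi_{j-1}+u_j\circ(\phi_{j-1}-y_j).
\]
For every choice, $\phi_j\in G_{K_4}$ and $\nu(\phi_j)\leq C\delta$.

Suppose that $\phi_{j-1}$ has been chosen. The function $w_y:=D^r\big(u_j\circ(\phi_{j-1}-y)\big)$ vanishes outside $K_4$ and is bounded by $C\delta/q$. Average over $y$ with respect to a fixed smooth probability density $\chi$ supported in $[-a,a]^n$. The average of $w_y$ is $D^r((u_j*\chi)\circ\phi_{j-1})$, and it is bounded by
\[
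C\|u_j*\chi\|\leq C|u_j|_0\leq C\eta\delta/q .
\]
Expanding the square in $\int|D^r\phi_{j-1}+w_y|^2$ and averaging, we find $y_j$ with
\[
\int|D^r\phi_j|^2\leq\int|D^r\phi_{j-1}|^2+C\delta^2\Big(\frac\eta q+\frac1{q^2}\Big).
\]
Put $f_2:=\phi_q$. Then $f_2\sim f_1$, by Lemma~\ref{move} and \ref{sim}. As $D^r\phi_0=0$ and $|D^rf_2|\leq C\delta$, we have
\[
\int|D^rf_2|^p\leq C\delta^p(\eta+1/q).
\]

\emph{Step 3: localization on small cubes.} By Lemma~\ref{slice}\,(b) and a sufficiently fine mollification, there is a smooth $X\in V_{K_5}$ with $\|f_2-\id-X\|\leq C\delta^2$. For small $\delta$, also $\int|D^rX|^p\leq C\delta^p(\eta+1/q)$. Apply Lemma~\ref{trunc} with $t:=\theta\delta$. Then
\[
\sum_{Q\in\cQ}|Q|\leq C\theta^{-p}(\eta+1/q).
\]
Choose $\eta$ and $q$ so that the right hand side is less than $\min(a^n,6^{-n}\beta)$. In particular, all $Q\in\cQ$ lie in $K_6$.

By Lemma~\ref{trunc}\,(a) and Lemma~\ref{third}, we can split $\cQ$ into $N\leq C$ classes $\cQ_1,\ldots,\cQ_N$ with two properties. The cubes of each class are pairwise disjoint. They lie in the interiors of dyadic cubes of a single base cube, whose union has measure at most $\beta$.

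Put $\sigma_0:=\id$. Given $\sigma_{i-1}$, apply Lemma~\ref{slice}\,(a) to $v=\sigma_{i-1}-\id$ and $X_Q$, for each $Q\in\cQ_i$. Adding the resulting fields $w$ to $\sigma_{i-1}$ gives $\sigma_i\in G_{K_6}$. By induction,
\[
\nu(\sigma_i)\leq C\delta,\qquad\Big\|\sigma_N-\id-\sum_{Q\in\cQ}X_Q\Big\|\leq C\delta^2 .
\]
Put $g_i:=\sigma_{i-1}^{-1}\sigma_i$ and $e:=f_2\sigma_N^{-1}$. Then
\[
f_2=e\,g_1\cdots g_N,\qquad e\in G_{K_6},\qquad\nu(e)\leq C\theta\delta,
\]
by Lemma~\ref{trunc}\,(b), \ref{norms} and \ref{chain}. Each $g_i$ is the identity outside $\bigcup\cQ_i$, and $\nu(g_i)\leq C\delta$.\medskip

\emph{Step 4: spreading.} Fix $i$ and apply Proposition~\ref{route} to the dyadic cubes belonging to $\cQ_i$. Each $Q\in\cQ_i$ lies in the interior of one $R\in\cR$. Hence $g_i=\prod_Rg_R$, with commuting factors $g_R\in G_R$ satisfying $\nu(g_R)\leq C\delta$.

Let $k:=\lceil\frac12\#T\rceil$. By Lemma~\ref{slice}\,(c),
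\[
g_R=h_{R,k}\cdots h_{R,1}\quad\mbox{with $h_{R,j}\in G_R$ and $\nu(h_{R,j})\leq C\delta/k$.}
\]
Choose distinct members $\gamma_{R,1},\ldots,\gamma_{R,k}$ of $T_R$. For $j\leq k$, $\gamma\in T$ and a colour~$z$, let $h_{j,\gamma,z}$ be the product of the $h_{R,j}$ over those $R$ for which $\gamma_{R,j}=\gamma$ and $(R,\gamma)$ has colour $z$. Then $h_{j,\gamma,z}\in G_{K_{12}}$ and $\nu(h_{j,\gamma,z})\leq C\delta/k$. In a suitable order, $g_i$ is the product of all $h_{j,\gamma,z}$. The number of these factors is $O(1)$, however many cubes there are. By Lemma~\ref{move} and \ref{sim},
\[
g_i\sim g_i':=\prod_z\Big(\prod_{j,\gamma}\gamma\,h_{j,\gamma,z}\,\gamma^{-1}\Big)\in G_{K_{13}} .
\]
For fixed $z$, the inner product consists of maps $\gamma h_{R,j}\gamma^{-1}$ whose supports lie in the pairwise disjoint sets $\gamma R$. Since $\gamma$ is linear and $\gamma^{\pm1}$ has norm at most~$2$, the inner product has $\nu\leq C\delta/k$. There are at most $3\theta\,\#T\leq6\theta k$ colours, so $\nu(g_i')\leq C\theta\delta$. Altogether,
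\[
f\sim f_3:=e\,g_1'\cdots g_N'\in G_{K_{13}},\qquad\nu(f_3)\leq C\theta\delta .
\]

\emph{Step 5: shrinking the support.} Apply Lemma~\ref{frag}\,(a) to $f_3$ and a fixed cover of $K_{13}$ by cubes of side $a$. Translate each of these cubes onto $\frac12K_1$ along a segment, which stays in the convex set $B'$. Let $f'$ be the product of the translated factors. By Lemma~\ref{move}, $f\sim f'\in G_{\frac12K_1}$, and $\nu(f')\leq C\theta\delta$. This last constant depends only on $n$ and $r$. So we may choose $\theta$ at the outset such that $C\theta\leq\kappa$.\Punkt

\section{Infinite products and Theorem B}\label{seccomm}
{\bf Proof of Theorem B.} First let $f\in G_{K_1}$. Take $m$ and $\delta_0$ from Proposition~\ref{reduce} for $\kappa:=\frac12\cdot4^{-r}$, and suppose that $0<\delta:=\nu(f)\leq\delta_0$. We construct $f_k\in G_{K_1}$ with $\nu(f_k)\leq4^{-rk}\delta$, starting with $f_0:=f$. Given $f_k$, the proposition yields $f_k=f_k'c_k$, and we put $f_{k+1}(x):=2f_k'(x/2)$. Here $c_k$ is a product of $m$ commutators of elements of $G_B$ with $\nu\leq m2^{-rk}\sqrt\delta$.

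For a diffeomorphism $h$, let $h^{(k)}(x):=2^{-k}h(2^kx)$. This operation respects products and preserves the condition $\det Dh=1$, and
\[
\nu(h^{(k)})\leq2^{(r-1)k}\nu(h).
\]
With $F_k:=f_k^{(k)}$ and $C_k:=c_k^{(k)}$, we have
\begin{equation}\label{tele}
F_k=F_{k+1}C_k\quad\mbox{in $G_{2^{-k}B}$.}
\end{equation}
Moreover, $\nu(F_k)\to0$, and $C_k$ is a product of $m$ commutators of elements of $G_{2^{-k}B}$ with $\nu\leq m2^{-k}\sqrt\delta$.

For $k$ of fixed parity, the balls $2^{-k}B$ are pairwise disjoint. So if $h_k\in G_{2^{-k}B}$ and $\nu(h_k)\to0$, the product of the $h_k$ over such $k$ converges in the $C^r$-norm. Its limit lies in $G_D$, where $D:=\{|x|\leq\frac65\}$, and it has $\nu=\sup_k\nu(h_k)$. These infinite products can be multiplied factor by factor. Consequently,
\[
C_{\rm ev}:=\prod_{k\ {\rm even}}C_k\quad\mbox{and}\quad C_{\rm odd}:=\prod_{k\ {\rm odd}}C_k
\]
are products of $m$ commutators of elements of $G_D$ with $\nu\leq m\sqrt\delta$. Put
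\[
P_1:=F_1F_3F_5\cdots,\qquad P_2:=F_2F_4F_6\cdots .
\]
Multiplying (\ref{tele}) over the even $k$ gives $P_2f=P_1C_{\rm ev}$. Multiplying over the odd $k$ gives $P_1=P_2C_{\rm odd}$. Hence $f=C_{\rm odd}C_{\rm ev}$.

Now let $K$ and $K'$ be as in the theorem. Choose cubes $Q_j\sub K$ as in Lemma~\ref{frag}\,(a). Take them so small that the map $x\mapsto s_jx+y_j$ (with $s_j>0$) which sends $K_1$ onto $Q_j$ sends $D$ into $K'$. Conjugation by this map preserves the condition $\det Dh=1$ and changes $\nu$ by a bounded factor. Applying the case just proved to each factor from Lemma~\ref{frag}\,(a) finishes the proof.\Punkt

\section{Simplicity and Theorem A}\label{secsimple}
Let $M$ be closed and connected, or $M=\R^n$. For an open set $U\sub M$, let $G(U)$ be the group of endpoints of continuous paths of volume-preserving $C^r$-diffeomorphisms which start at the identity and have supports in a compact subset of $U$. Let $N\sub G(M)$ be the subgroup generated by all $G(U)$, where $U$ is a box. For $M=\R^n$ we have $N=G(M)$, because every compact set lies in a box.

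\begin{la}\label{boxes}
For each box $U$, the group $G(U)$ is perfect. For each cover of $M$ by boxes $V$, the groups $G(V)$ generate $N$. Moreover, $N$ is normal in $G(M)$.
\end{la}
\begin{proof}
Let $f\in G(U)$. A path defining $f$ lies in $G_K$ for some cube $K\sub U$. Subdividing it, we write $f$ as a product of elements of $G_K$ arbitrarily close to the identity. By Lemma~\ref{slice}\,(b), elements of $G_Q$ near the identity are joined to it within $G_Q$, for every cube $Q$ (rescale if the side exceeds $1$). So the first assertion follows from Theorem~B, with $K'\sub U$. The second follows from Lemma~\ref{frag}\,(a), applied to cubes $Q_j$ each of which lies in a member of the cover.

Given $g\in G(M)$, choose the cover so fine that every $g(V)$ lies in a box. Then $gG(V)g^{-1}=G(g(V))\sub N$, which proves the third assertion.
\end{proof}

The following argument is the classical one of Higman and Epstein (cf.\ \cite{Eps}).

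\begin{prop}\label{simple}
The group $N$ is perfect and simple.
\end{prop}
\begin{proof}
It is generated by perfect subgroups. Let $L$ be a normal subgroup of $N$ containing some $g\neq\id$, and choose a box $V$ with $g(V)\cap V=\emptyset$. For $h,k\in G(V)$, the element $gh^{-1}g^{-1}$ commutes with $h$ and $k$. Thus $[h,k]=[[h,g],k]\in L$. Since $G(V)$ is perfect, $G(V)\sub L$.

The orbits of $N$ on $M$ are open, as one sees from flows of cut-off constant fields. So $N$ acts transitively. For each $x\in M$, there are therefore $h\in N$ and a box $V_x\ni x$ with $h(V_x)\sub V$. Then $G(V_x)\sub h^{-1}G(V)h\sub L$, and $L=N$ by Lemma~\ref{boxes}.
\end{proof}

\noindent{\bf Proof of Theorem A.} For $\R^n$, the assertion is Proposition~\ref{simple}. Let $M$ be closed and $G:=G(M)=\Diff^r_\mu(M)_0$. As $N$ is perfect,
\[
N\sub[G,G]\sub\ker(\Flux).
\]
It remains to show that $\ker(\Flux)\sub N$.

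Identify $H^{n-1}(M,\R)$ with the space $\cH$ from Lemma~\ref{frag}\,(b). For $f$ near the identity, define $\vartheta(f)\in\cH$ like the flux, but using the shortest geodesics from $x$ to $f(x)$. Integrals of closed forms are homotopy invariant, and our maps preserve $\mu$. Hence $\vartheta(fg)=\vartheta(f)+\vartheta(g)$ near the identity, and the flux of a finely subdivided path is the sum of the $\vartheta(f_{t_i}f_{t_{i-1}}^{-1})$.

For small $Z\in\cH$ we have $\vartheta(\Fl^Z_1)=Z$, because $\int_M\alpha(Z)\mu=\int_M\alpha\wedge i_Z\mu$. For $h\in G_{Q_j}$ near the identity we have $\vartheta(h)=0$, because closed forms are exact on a box. Put $s(Z):=\Fl^Z_1N\in G/N$. Lemma~\ref{frag}\,(b) now shows that
\begin{equation}\label{localflux}
fN=s(\vartheta(f))\quad\mbox{for all $f$ near the identity.}
\end{equation}
Applied to $\Fl_1^Z\Fl_1^{Z'}$, this gives $s(Z)s(Z')=s(Z+Z')$ for small $Z$ and $Z'$. Since $s(Z)=s(Z/k)^k$ for all $k\in\N$, the map $s\colon\cH\to G/N$ is a homomorphism. By (\ref{localflux}), the endpoint of a path with flux $Z$ lies in the coset $s(Z)$. An element of $\ker(\Flux)$ is the endpoint of a path with flux $0$, as we may correct any given path by a loop. It therefore lies in $N$.\Punkt

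\appendix
\section{Proof of the one-third trick}\label{appA}
{\bf Proof of Lemma~\ref{third}.} Choose $k\geq0$ such that $d:=18a\,2^{-k}$ satisfies $3\ell<d\leq6\ell$. The sets $-12a+d{\mathbb Z}$ and $-6a+d{\mathbb Z}$ have distance $d/3$, because $6a=2^kd/3$. A closed interval of length $\ell$ in $[-6a,6a]$ therefore misses one of them. It then lies in the interior of an interval of generation $k$ of $[-12a,6a]$ or of $[-6a,12a]$. Apply this to each factor of $Q-e_1$.\Punkt

\end{document}
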